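\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rin}{\operatorname{in}}
\newcommand{\rout}{\operatorname{out}}

\begin{document}

\title[Exceptional times on the UIPT]{Exceptional times for dynamical percolation on the uniform infinite planar triangulation}
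\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical dynamical site percolation on the uniform infinite planar triangulation: the map is frozen, and each vertex resamples its colour at rate one. At a fixed time all clusters are finite. We prove that there are nevertheless exceptional times at which an infinite cluster exists, and that almost surely they form a set of Hausdorff dimension $3/8$. We also show that, given the map, the root is connected to distance $r$ with probability $r^{-5/8+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
In dynamical percolation \cite{HPS}, each vertex of a graph is open or closed and is resampled by its own Poisson clock. The correlation of an event between two times is the Laplace transform of the total clock rate carried by its Fourier spectral sample. When the geometry is random, this rate becomes, in the scaling limit, the mass of a Gaussian multiplicative chaos (GMC) on a fractal set. This led Garban, Holden, Sep\'ulveda and Sun \cite{GHSS} to prove that subcritical GMC over any base measure of finite energy has negative moments of all orders.

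The model behind their question is dynamical percolation on random planar maps. A basic problem is whether it decorrelates fast enough for an infinite cluster to appear at criticality. The closest earlier results are the following.
\begin{itemize}
\item On the triangular lattice, such \emph{exceptional times} exist \cite{SS} and form a set of Hausdorff dimension $31/36$ \cite{GPS}. A proof without spectral tools is given in \cite{TV}.
\item On the uniform infinite planar triangulation (UIPT) of \cite{AS}, site percolation has critical parameter $1/2$ and does not percolate there \cite{Angel}. Several exponents are known after averaging over the map \cite{GMS,Menard}.
\item Liouville dynamical percolation, whose clocks are driven by a GMC of parameter $\gamma$, is constructed in \cite{LDP}. It is shown there to be mixing for $\gamma<\sqrt{3/2}$ and, using \cite{GHSS}, polynomially mixing for $\gamma<\sqrt{3/4}$.
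\item Holden and Sun \cite{HS} used this mixing to find the quenched scaling limit of percolation on random triangulations of polygons. Their proof goes through a dynamics in which only macroscopically pivotal vertices are updated.
\end{itemize}

\subsection{Results}
Let $T$ be the UIPT, with root vertex $o$. Given $T$, let $(\omega_t)_{t\ge0}$ be the stationary process in which each vertex, independently and at rate one, chooses afresh to be open or closed with probability $1/2$. We write $\bP,\bE$ for the law of the map, and $\P,\E$ for percolation given the map. To our knowledge, even the existence of exceptional times for this process was open.

\begin{thm}\label{t.main}
Almost surely, the set of times $t$ at which $\omega_t$ has an infinite open cluster has Hausdorff dimension $3/8$. The same holds for the set of times at which $o$ belongs to an infinite open cluster.
\end{thm}

The dimension is determined by the quenched one-arm exponent, which we also compute.

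\begin{thm}\label{t.arm}
For almost every $T$, as $r\to\infty$,
\[
\P(o\text{ is joined by an open path to a vertex at distance }r)=r^{-5/8+o(1)}.
\]
\end{thm}

Informally, the ball of radius $r$ has conformal size $r^6$, so the planar one-arm exponent $5/48$ becomes $5/8$. Connections at scale $r$ decorrelate in time $1/r$, which leaves a set of dimension $1-5/8$. The annealed exponents of \cite{GMS,Menard} would suggest $1/2$ in both theorems, but they are governed by atypical maps.

Exceptional times depend on all large scales of a single map, whereas the limit theorem of \cite{HS} has no rate and concerns a dynamics with a cut-off. We remove the cut-off by comparing Dirichlet forms. We then use the Markov property of $T$ to bootstrap estimates at one scale into power laws, in the spirit of \cite[Section 4]{GHSS}. The key output is that having four arms at two times costs an exponent at least $\sqrt{31}-1$, which exceeds the volume exponent $4$.

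The role of the corresponding lattice inequality $5/2>2$ is known from \cite{GPS,TV}, and we follow these works in comparing correlations through pivotal events. Our chains of good annuli are modelled on arguments for the Liouville quantum gravity metric \cite{GM}.

\begin{remark}
We use triangulations of type II: multiple edges are allowed, but loops are not. The simple UIPT is obtained by collapsing the finite regions bounded by double edges \cite{AS}. This does not affect the existence of an infinite cluster, so the first assertion of Theorem \ref{t.main} holds for it as well.
\end{remark}

\section{Preliminaries}

\subsection{The UIPT and its peeling}\label{s.uipt}
The facts in this subsection are from \cite{AS,Angel,CLG}. The Boltzmann triangulation $M_\ell$ of the $\ell$-gon gives weight $(2/27)^n$ to each triangulation with $n$ inner vertices. Let $|M_\ell|$ be its number of inner vertices. The enumeration formula gives $\bP(|M_\ell|=n)\le C\ell^3n^{-5/2}$, and hence
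\begin{equation}\label{e.boltz}
\bE|M_\ell|^q\le C_q\,\ell^{2q},\qquad 1\le q<3/2 .
\end{equation}

The UIPT is usually rooted at an oriented edge, with origin $o$. From now on, $\bP$ is that law biased by $1/\deg(o)$. The bias is bounded and does not change the null sets. It makes $T$ unimodular: for $F\ge0$,
\begin{equation}\label{e.mtp}
\bE\sum_vF(T,o,v)=\bE\sum_vF(T,v,o).
\end{equation}
Let $e$ be a finite rooted triangulation with $|e|$ vertices and one simple hole, of perimeter $p$ and not incident to $o$. Write $e\subset T$ if $T$ is obtained by filling the hole. There is a function $W$ such that
\begin{equation}\label{e.markov}
\bP(e\subset T)=\deg(o)^{-1}(2/27)^{|e|}\,W(p).
\end{equation}
Given $e\subset T$, the law of the map filling the hole depends only on $p$.

Let $B_r(v)$ be the set of vertices within distance $r$ of $v$. The \textbf{hull} $H_r(v)$ is the union of the faces incident to $B_{r-1}(v)$ and of the finite components of its complement. Its boundary $\cC_r(v)$ is a simple cycle at distance exactly $r$ from $v$. Radii are rounded down, and $v$ is omitted when $v=o$. We often use that $w\in H_r(v)$ implies $H_s(w)\subset H_{r+s}(v)$. We also fix an infinite geodesic ray $\mathsf g$ from $o$.

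The \textbf{peeling by layers} reveals $T$ one triangle at a time, filling in the finite regions that it cuts off. After $n$ steps, the explored region is bounded by a simple cycle of length $P_n$, with $P_0=2$, whose vertices are at distance $\rho_n$ or $\rho_n+1$ from $o$. The next triangle is attached to an edge with an endpoint at distance $\rho_n$. The height $\rho_n$ increases when the last such vertex is swallowed, and at that moment the explored region is a hull. Under the unbiased law, the following holds.
\begin{itemize}
\item $(P_n)$ is the Doob transform, by an increasing function $\mathsf w(p)\asymp\sqrt p$, of a centred random walk killed below $2$. The steps of the walk are $+1$ and $-k$ for $k\ge1$, the latter with probability $\asymp k^{-5/2}$.
\item A step $-k$ swallows $k$ boundary vertices, on either side with equal probability. Given $(P_n)$, the regions cut off are independent, with the laws of the corresponding $M_{k+1}$.
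\item $P_n\to\infty$. If $\tau_p$ is the first time that $P_n=p$, then $\tau_p/p^{3/2}$ is tight.
\end{itemize}

\subsection{Annuli and arm events}
An \textbf{annulus} is the closed region between two disjoint simple cycles, one surrounding the other. A \textbf{sub-annulus} of $A$ is an annulus contained in $A$ that surrounds its hole. Let $A_v(a,b)$ be the annulus between $\cC_a(v)$ and $\cC_b(v)$.

A \emph{crossing} of $A$ is a path in $A$ joining its two boundaries, and a \emph{circuit} is a cycle in $A$ surrounding its hole. Since faces are triangles, there is a closed crossing if and only if there is no open circuit. We use four events:
\begin{align*}
\cA_1(A)&=\{\text{there is an open crossing}\},\\
\cA_2(A)&=\{\text{there are an open crossing and a closed crossing}\},\\
\cA_4(A)&=\{\text{two distinct open clusters of $A$ cross $A$}\},\\
\cA_\circ(A)&=\{\text{there is an open circuit}\}.
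\end{align*}
Their $\P$-probabilities are $\alpha_j(A)$. We write $(a,b)$ for the argument $A_o(a,b)$, and $\cA_1,\cA_2,\cA_4$ are sure events when the radii are too close to define an annulus. Let $E_r$ be the event that an open path joins $o$ to $\cC_r$. Finally, set
\[
x_1=\tfrac5{48},\qquad x_2=\tfrac14,\qquad x_4=\tfrac54,\qquad \zeta(\lambda)=\sqrt{1+12\lambda}-1 .
\]
Note that $\zeta'(0)=6$, $\zeta(x_2)=1$, $\zeta(x_4)=3$ and $\zeta(2x_4)=\sqrt{31}-1>9/2$.

\subsection{Three useful inequalities}
Given $\bp=(p_v)$, let $\omega'$ be obtained from $\omega$ by resampling each $v$ independently with probability $p_v$. For a function $f$ of finitely many vertices, with Fourier--Walsh coefficients $\hat f$, let
\[
\Pi_\bp(f)=\E[f(\omega)f(\omega')]=\sum_U\hat f(U)^2\prod_{v\in U}(1-p_v).
\]
This is decreasing in $\bp$. We identify events with their indicators, and write $\Pi_t$ when $p_v\equiv1-e^{-t}$. Let $\nabla_vf$ be the change in $f$ when $v$ goes from closed to open.

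\begin{lemma}\label{l.three}
Let all events and functions below depend on finitely many vertices.
\begin{enumerate}
\item If $E,E'$ are increasing, then $\Pi_\bp(E\cap E')\ge\Pi_\bp(E)\Pi_\bp(E')\ge\Pi_\bp(E)\P(E')^2$.
\item Let $\bp^D$ be $\bp$ with the entries in $D$ replaced by $1$. Let $\Lambda_D$ be the event that changing colours in $D$ can change the occurrence of $E$. Then
\[
\Pi_\bp(E)-\Pi_{\bp^D}(E)\le\Pi_\bp(\Lambda_D).
\]
\item For any function $F$,
\[
\P\big(F(\omega_s)=1\text{ for some }s\le t\big)\le e\Big(\E F^2+t\sum_v\E(\nabla_vF)^2\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Harris' inequality, since the pairs $(\omega_v,\omega'_v)$ are independent and each is positively associated. Part (2) is a form of \cite[Lemma 2.2]{GPS}: the left side equals $\Pi_\bp(g)$ for $g=\1_E-\P(E\mid\omega_{D^c})$, and $|g|\le\1_{\Lambda_D}$.

Part (3) is the classical capacity bound. Let $\tau$ be the hitting time of $\{F=1\}$ and $\varphi=\E[e^{-\tau/t}\mid\omega_0]$. Among functions equal to $1$ on $\{F=1\}$, $\varphi$ minimises $\E\varphi^2+\frac t4\sum_v\E(\nabla_v\varphi)^2$. The minimum is $\E\varphi\ge e^{-1}\P(\tau\le t)$.
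\end{proof}

\subsection{The scaling limit}\label{s.limit}
Let $\gamma=\sqrt{8/3}$. Let $h$ be the field of a $\gamma$-quantum disk of unit boundary length on $\D$, with area measure $\mu_h$ and metric $D_h$. This space is the Brownian disk \cite{MS,GM}.

Consider percolation on the inner vertices of $M_\ell$, with monochromatic boundary. Its interfaces form a collection $\Gamma(\omega)$ of disjoint simple dual loops. Collections of loops converge if their macroscopic loops can be matched one to one and converge uniformly. The following is our main external input.

\begin{thm}[{\cite[Theorems 1.5 and 1.6, Lemmas 3.2 and 3.3]{HS}}]\label{t.HS}
There are constants $c_1,c_2,c_3>0$, a coupling of the $M_\ell$ with $h$, and maps $\phi_\ell$ from the vertices of $M_\ell$ to $\overline\D$, such that the following holds as $\ell\to\infty$.
\begin{enumerate}
\item[(a)] Almost surely, $\sup_{v,w}|c_1\ell^{-1/2}d(v,w)-D_h(\phi_\ell v,\phi_\ell w)|\to0$. The image of $c_2\ell^{-2}$ times counting measure converges to $\mu_h$, and the image of the boundary cycle converges uniformly to $\partial\D$.
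\item[(b)] The conditional law of $\phi_\ell(\Gamma(\omega))$ converges in probability to the law of $\mathrm{CLE}_6$ in $\D$.
\item[(c)] Let $(\omega^\delta_t)$ be the stationary dynamics in which each inner vertex has a clock of rate $c_3\ell^{-1/2}$, but is resampled only if it is $\delta$-pivotal. As $\ell\to\infty$ and then $\delta\to0$, the sequence $(\phi_\ell(\Gamma(\omega_i^\delta)))_{i\in\mathbb N}$ converges in law, jointly with $h$, to a sequence $(\Gamma_i)$. Given $h$, this is a stationary ergodic sequence of $\mathrm{CLE}_6$'s.
\end{enumerate}
\end{thm}

All we need about being $\delta$-pivotal is that it does not depend on the colour of the vertex itself. The ergodicity in (c) comes from \cite{LDP}. In \cite{HS} these convergences are stated for abstract loop-decorated metric measure spaces. They can be read through one set of maps $\phi_\ell$ because the limit space determines $h$ \cite{MS}, and because an isometry of a topological disk that fixes the boundary is the identity, by Ker\'ekj\'art\'o's theorem on compact groups of homeomorphisms.

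Let $\mathbb A$ be a round annulus with centre $z$ and ratio of radii $\lambda\ge2$, whose outer disk lies in $\D$. Convergence from the triangular lattice \cite{CN} and the arm exponents \cite{SW,LSW} give, uniformly in $\mathbb A$,
\begin{align}
\P(\text{the $\mathrm{CLE}_6$ loops cross $\mathbb A$ at least $j$ times})&\le\lambda^{-x_j+o(1)},\quad j=2,4,\label{e.cle}\\
\P(\text{no $\mathrm{CLE}_6$ loop contained in $\mathbb A$ winds around $z$})&=\lambda^{-x_1+o(1)}.\label{e.cle1}
\end{align}
By Russo--Seymour--Welsh estimates, the last probability is at most $1-2c_0$ for a universal $c_0>0$.

If $z$ is sampled from $\mu_h$, then zooming in at $z$ gives the $\gamma$-quantum cone, with convergence in total variation on bounded neighbourhoods \cite[Section 4.3]{DMS}. The law of the cone is invariant under multiplying distances by a constant. In its circle average embedding, its field on $\D$ is a whole-plane Gaussian free field with mean zero on $\partial\D$, minus $\gamma\log|\cdot|$.

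Let $h_r(0)$ be the circle averages of this field. Set $\xi=1/\sqrt6$, $Q=5/\sqrt6$, and
\[
Z_m=\xi\,(h_{e^{-m}}(0)-Qm),\qquad m\ge0 .
\]
This is a Gaussian random walk from $0$, with steps of mean $-1/6$ and variance $1/6$. By \cite[Proposition 3.1]{DFGPS} and Weyl scaling, the distances across and around the annuli $\{e^{-m-i}<|w|<e^{-m}\}$, $i=1,2$, satisfy
\begin{equation}\label{e.dfgps}
\bP\big(\text{one of them is outside }[e^{Z_m}/y,\ ye^{Z_m}]\big)\le C_q\,y^{-q}
\end{equation}
for all $q$ and $y\ge1$, uniformly in $m$.

\subsection{A useful change of measure}
Let $\bQ_\ell$ be the law of $M_\ell$ biased by $|M_\ell|$, together with a uniform inner vertex $v$ and a uniform root edge at $v$. Hulls around $v$ are defined by filling every component except the one that contains the boundary.

\begin{lemma}\label{l.couple}
The total variation distance between $H_r$ under $\bP$ and $H_r(v)$ under $\bQ_\ell$ is at most $\bQ_\ell(d(v,\partial M_\ell)\le r)+o(1)$ as $r\to\infty$, uniformly in $\ell$.
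\end{lemma}

\begin{proof}
Let $e$ be as in \eqref{e.markov}. Write $e\subset M_\ell$ if $M_\ell$ is obtained by gluing to the hole an annulus whose other boundary is $\partial M_\ell$. The total weight of such annuli depends only on $p$ and $\ell$. Hence, for some function $\psi_\ell$,
\[
\bQ_\ell(e\subset M_\ell)=\psi_\ell(p)\,\bP(e\subset T).
\]
Peel $T$ from $H_1$ until the perimeter first equals $p$. This happens almost surely if $|\cC_1|\le p$, since upward steps have size one. Distinct outcomes $e$ give disjoint events $\{e\subset M_\ell\}$. Summing over them, we get $\psi_\ell(p)\le\bar\psi(p):=1/\bP(|\cC_1|\le p)$.

The function $\bar\psi$ is bounded and tends to $1$. Applying the display to the possible hulls of radius $r$, we find that the distance is at most $\bQ_\ell(d(v,\partial M_\ell)\le r)+\bE[\bar\psi(|\cC_r|)-1]$. The last term tends to $0$ because $|\cC_r|\to\infty$.
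\end{proof}

\section{The UIPT decouples across scales}

The peeling reaches a given perimeter exactly, and the map outside is then independent of the past. We first locate the height $R_p=\rho_{\tau_p}$ at which this happens.

\begin{lemma}\label{l.peel}
For $p\ge2$ and $x\ge1$,
\[
\bP(R_p>x\sqrt p)+\bP(R_p+1<\sqrt p/x)\le Ce^{-cx}.
\]
Moreover, $\bE|H_r|^q\le C_qr^{4q}$ for $1\le q<3/2$.
\end{lemma}

\begin{proof}
We may use the unbiased law. The chain started from $2$ visits every level on its way up. So from any lower level it reaches $4k$ within $Ck^{3/2}$ steps with probability at least $1/2$. From a level $p'\ge4k$, it stays above $2k$ forever with probability $\mathsf w(p'-2k+1)/\mathsf w(p')\ge c$. Hence, from any state, the expected time spent in $[k,2k]$ is at most $Ck^{3/2}$.

Let $\Delta_n=P_{n+1}-P_n$. Since $\mathsf w$ is increasing, $\bE[|\Delta_n|\mid P_n]\le C$ and $\bE[\Delta_n^2\mid P_n]\le C\sqrt{P_n}$. It follows that, from any state, the sums
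\[
\Sigma=\sum_{n<\tau_p}\frac{|\Delta_n|}{P_n},\qquad\Sigma'=\sum_{n<\tau_p}\Delta_n^2
\]
have means at most $C\sqrt p$ and $Cp^2$. Their terms are bounded by $1$ and $p^2$. By the Markov property, $\Sigma/\sqrt p$ and $\Sigma'/p^2$ have uniformly exponential tails.

A layer that starts with perimeter $k$ contributes at least $1/2$ to $\Sigma$. Indeed, either the perimeter climbs to $2k$, or $k$ vertices are swallowed while it stays below $2k$. Thus $R_p\le1+2\Sigma$, which gives the upper tail.

For the lower tail, assume that $x$ is large and $x\le\sqrt p$, and let $N=p^{3/2}/\sqrt x$. A step $\Delta$ of the free walk satisfies $\bE e^{\lambda\Delta}\le e^{C\lambda^{3/2}}$ for $\lambda\in[0,1]$. Taking $\lambda=cx/p$, we see that the walk climbs from $\lceil p/2\rceil$ to $p$ within $N$ steps with probability at most $e^{-cx}$. The Doob transform multiplies this by a bounded factor, so $\bP(\tau_p\le N)\le Ce^{-cx}$.

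At least half of the steps, up to one, start from a perimeter $\ge3$. Each of these swallows a vertex at the current height with conditional probability at least $c$. Before $\tau_p$, each layer has at most $p$ vertices. So if $\tau_p>N$, then $(R_p+1)p\ge cN$ outside an event of probability $e^{-cN}$. This gives the lower tail.

Finally, condition on $(P_n)$ and use \eqref{e.boltz} with Minkowski's inequality. The volume explored at time $\tau_p$ has $L^q$ norm at most $C\|1+\Sigma'\|_q\le Cp^2$. The explored region contains $H_r$ once $R_p\ge r$. Decompose according to the first $p=4^ir^2$ for which this holds. H\"older's inequality and the lower tail give the moment bound.
\end{proof}

Let $X$ be a function of annuli, viewed as maps with an inner and an outer boundary. Call $X$ \emph{decreasing} if $X(A)\le X(A')$ for every sub-annulus $A'$ of $A$, and \emph{increasing} if the reverse inequality holds. Set $X^+(a,b)=X(2a,b/2)$ in the first case, and $X^+(a,b)=X(a/2,2b)$ in the second.

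\begin{lemma}[Decoupling]\label{l.dec}
Let $X$ be increasing or decreasing, with values in $[0,1]$. Let $2\le u\le a$ and $b\ge8a$, and let $Y\in[0,1]$ be a function of $H_{a/u}$. Then
\[
\bE[Y\,X(a,b)]\le\bE[Y]\,\bE[X^+(a,b)]+Ce^{-c\sqrt u}.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is large. Let $p=\lceil a^2/u\rceil$ and $G=\{a/u\le R_p\le a/4\}$. By Lemma \ref{l.peel}, $\bP(G^c)\le Ce^{-c\sqrt u}$.

Let $e$ be the region explored at time $\tau_p$. Given $G$, the map outside $e$ is independent of $e$, and $e$ determines $Y$. The hull of radius $k$ around $e$ lies between $H_{R_p+k}$ and $H_{R_p+k+1}$. Let $\tilde A$ be the annulus between the hulls around $e$ of radii $a$ and $b/2$ if $X$ is decreasing, and of radii $a/2$ and $b$ if $X$ is increasing. It depends only on the map outside $e$. On $G$ we have $X(a,b)\le X(\tilde A)\le X^+(a,b)$. Therefore
\[
\bE[Y\,X(a,b);G]\le\bE[Y;G]\,\bE[X(\tilde A)\mid G]\le\bE[Y\mid G]\,\bE[X^+(a,b)],
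\]
and $\bE[Y\mid G]\le\bE[Y]+\bP(G^c)$.
\end{proof}

Call $X$ \emph{submultiplicative} if it is decreasing, takes values in $[0,1]$, and satisfies $X(A)\le X(A_1)X(A_2)$ for disjoint sub-annuli $A_1,A_2$ of $A$.

\begin{lemma}[Bootstrap]\label{l.boot}
Let $\beta>\beta'>0$, let $L\ge L_0(\beta,\beta')$, and let $X$ be submultiplicative. Suppose that $\bE X(a',b')\le(a'/b')^\beta$ whenever $a\le a'<b'\le b$ and $\log(b'/a')\in[L,3L]$. Then $\bE X(a,b)\le e^{\beta'L}(a/b)^{\beta'}$.
\end{lemma}

\begin{proof}
Let $\varphi(l)$ be the supremum of $\bE X(a',b')$ over $a\le a'<b'\le b$ with $\log(b'/a')=l$. We show that
\[
\varphi(l)\le\tfrac12e^{-\beta'(l+4\sqrt l)}\qquad\text{for }l\ge L .
\]
For $l\le3L$ this follows from the hypothesis. For $l>3L$, write $l=2m+\sqrt m$, so that $L\le m\le l/2$. We have $X(a',b')\le X(a',a'e^m)\,X(b'e^{-m}/4,b')$. Lemma \ref{l.dec} with $u=e^{\sqrt m}/4$ gives
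\[
\varphi(l)\le\varphi(m)^2+C\exp(-ce^{\sqrt m/2}).
\]
Since $2m+8\sqrt m\ge l+4\sqrt l$, the bound for $m$ implies the bound for $l$ when $L_0$ is large.
\end{proof}

\section{Arm probabilities satisfy KPZ bounds}

We now read estimates at one scale from the scaling limit, and bootstrap them. In a quantum surface with a marked point, let $\rin(a)$ and $\rout(a)$ be the Euclidean inradius and outradius, about that point, of the filled metric ball of radius $a$. The next lemma is a version of the KPZ computation of \cite{DS}.

\begin{lemma}\label{l.cone}
In the $\gamma$-quantum cone, for each $\lambda>0$, as $K\to\infty$,
\[
\bE\Big[1\wedge\Big(\frac{\rout(1)}{\rin(K)}\Big)^{\lambda}\Big]\le K^{-\zeta(\lambda)+o(1)}.
\]
Moreover, $\bP(\rout(K)/\rin(1)\le K^{6+\eps})\to1$ for each $\eps>0$.
\end{lemma}

\begin{proof}
By scale invariance we may use the radii $1/K$ and $1$. Let $u=\log K$ and fix a small $\eps>0$. Outside an event of probability $o(K^{-q})$ for every $q$, the following two statements hold. First, for every $m$, the distances in \eqref{e.dfgps} are within a factor $(K(m+1))^{\eps/4}$ of $e^{Z_m}$. Second, $Z_m\le-m/12$ for all $m\ge u^2$. We work on this event.

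For $y>0$, let $k(y)$ be the smallest $k$ such that $Z_m\le-yu$ for all $m\ge k$. Put $k=k(\eps)$ and $l=k(1-\eps)$, which lie in $[1,u^2+1]$. The paths across and around the annuli of index $m\ge k$ form a connected set that accumulates at $0$ and has total length less than $1$. Hence $\rin(1)\ge e^{-k-1}$. The distance across the annulus of index $l-1$ exceeds $1/K$, so $\rout(1/K)\le e^{-l+1}$. Also, $Z_{k-1}-Z_l\ge(1-2\eps)u$.

The number $\zeta=\zeta(\lambda)$ solves $\zeta/6+\zeta^2/12=\lambda$. So $\bE e^{\zeta(Z_i-Z_j)}=e^{\lambda(j-i)}$ for $i<j$, and our event contributes at most
\[
C\sum_{0\le i<j\le u^2+1}e^{-\lambda(j-i)}\,\bP\big(Z_i-Z_j\ge(1-2\eps)u\big)\le Cu^4K^{-(1-2\eps)\zeta}.
\]
This proves the first claim. The same reasoning gives $\rin(1/K)\ge e^{-k(1+\eps)-1}$. The second claim follows, since $k(y)/u\to6y$ and $\rout(1)<\infty$.
\end{proof}

\begin{prop}\label{p.one}
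Let $\eps,\sigma,q>0$. For every large enough $K$ there are $r_0$ and $c>0$ such that, for all $r\ge r_0$:
\begin{enumerate}
\item[(i)] $\bE[\alpha_j(r,Kr)^\sigma]\le K^{-\zeta(\sigma x_j)+\eps}$ for $j=1,2,4$;
\item[(ii)] $\bE[\Pi_t(\cA_4(r,Kr))]\le K^{-\zeta(2x_4)+\eps}$ for $t\ge r_0/r$;
\item[(iii)] $\bP(\alpha_1(r,Kr)<K^{-5/8-\eps})\le\eps$;
\item[(iv)] $\bP(\alpha_\circ(r,Kr)<c_0)\le K^{-q}$;
\item[(v)] $\bP(|B_{r/2}(w)|<cr^4\text{ for some }w\in\cC_{2r})\le K^{-q}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $K$ and a small $a>0$, and choose $\ell=\ell(r)$ with $c_1r/\sqrt\ell\to a$. By \eqref{e.boltz}, the bias defining $\bQ_\ell$ is uniformly integrable. So Theorem \ref{t.HS} holds under $\bQ_\ell$, with $h$ biased by its area. We may assume that $\phi_\ell(v)$ converges to a point $z$ sampled from $\mu_h$.

By Lemma \ref{l.couple}, we may replace $(T,o)$ by $(M_\ell,v)$, with an error that vanishes as $r\to\infty$ and then $a\to0$. With a similar error, we assume that $\rout(2Ka)$ is less than the Euclidean distance from $z$ to $\partial\D$. Define
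\begin{align*}
\mathbb A^-&=\{w:\rout(2a)\le|w-z|\le\rin(Ka/2)\},\\
\mathbb A^+&=\{w:\rin(a/2)\le|w-z|\le\rout(2Ka)\}.
\end{align*}
As $a\to0$, the laws of their ratios of radii converge to those in the cone.

By Theorem \ref{t.HS}(a), discrete paths to the boundary that avoid a ball have limits that avoid the limiting ball. Conversely, a continuum path that avoids a slightly larger ball is approximated by such discrete paths. Thus, for large $r$, the annulus $A(r,Kr)$ is mapped into $\mathbb A^+$. Also, $H_r$ is mapped into the hole of $\mathbb A^-$, and $\cC_{Kr}$ and its exterior are mapped outside $\mathbb A^-$.

Extend $\phi_\ell$ linearly to the faces. Consider a simple loop whose image stays at a fixed positive distance from $z$. All preimages of $z$ are close to $v$, so they lie on the same side of the loop as $v$. The image of the boundary winds once around $z$. Hence the loop surrounds $v$ if and only if its image winds around $z$.

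\smallskip\noindent\emph{Static estimates.}
For $j=2,4$, the event $\cA_j(r,Kr)$ forces the image loops to cross $\mathbb A^-$ at least $j$ times. This is a closed condition on the loops. The event $\cA_1(r,Kr)$ forbids any interface loop in $A(r,Kr)$ that surrounds $v$. By Theorem \ref{t.HS}(b), \eqref{e.cle} and \eqref{e.cle1}, for any $\eps'>0$ the probability $\alpha_j(r,Kr)$ is asymptotically at most
\[
C\big(1\wedge\rout(2a)/\rin(Ka/2)\big)^{x_j-\eps'}.
\]
Lemma \ref{l.cone} gives (i).

If no interface loop in $A(r,Kr)$ surrounds $v$, there is a monochromatic crossing. So $2\alpha_1(r,Kr)$ is asymptotically at least the probability in \eqref{e.cle1} for $\mathbb A^+$. The second part of Lemma \ref{l.cone} gives (iii).

An interface loop in $A(r,Kr)$ that surrounds $v$ has an open circuit on one of its sides. So $\alpha_\circ(r,Kr)\ge c_0$ asymptotically, provided that the ratio of radii of $\mathbb A^-$ exceeds $2$. Lemma \ref{l.cone} with large $\lambda$ gives (iv). Part (v) follows from Theorem \ref{t.HS}(a), because the $\mu_h$-masses of the balls of radius $a/4$ have a positive infimum.

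\smallskip\noindent\emph{The dynamical estimate.}
Let $f$ be the indicator of $\cA_4(r,Kr)$. Let $\mathcal L$ be the generator of the full dynamics with rate $c_3\ell^{-1/2}$, and $\mathcal L^\delta$ the generator of $\omega^\delta$. Being $\delta$-pivotal does not depend on the colour of the vertex, so both are self-adjoint and $0\le-\mathcal L^\delta\le-\mathcal L$. Since $e^{-x}\le(1+x)^{-1}$ and inversion is operator decreasing, for $N>0$,
\begin{align*}
\Pi_{c_3N\ell^{-1/2}}(f)\le\langle f,(1-N\mathcal L)^{-1}f\rangle&\le\langle f,(1-N\mathcal L^\delta)^{-1}f\rangle\\
&\le\int_0^\infty e^{-s}\,\E\big[f(\omega_0^\delta)f(\omega^\delta_{\lfloor Ns\rfloor})\big]\,ds .
\end{align*}
The last step uses that correlations of a reversible process decrease in time.

Let $\mathcal F$ be the closed set of loop collections that cross $\mathbb A^-$ at least four times, or the set of all collections if $\mathbb A^-$ is degenerate. Average over the map and let $r\to\infty$, then $\delta\to0$. By Theorem \ref{t.HS}(c), the right side is asymptotically at most
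\[
\int_0^\infty e^{-s}\,\bE\big[\P(\Gamma_0\in\mathcal F,\ \Gamma_{\lfloor Ns\rfloor}\in\mathcal F\mid h,z)\big]\,ds .
\]
By the ergodic theorem, this tends to $\bE[\P(\Gamma_0\in\mathcal F\mid h,z)^2]$ as $N\to\infty$. Now choose $a$ small and then $N$ large, and use \eqref{e.cle} and Lemma \ref{l.cone}. As $\ell^{-1/2}$ is asymptotically a constant times $1/r$, this proves (ii).
\end{proof}

\begin{corollary}\label{c.all}
For $\eps,\sigma,q>0$ there is $C$ such that, for all $1\le a<b$,
\begin{align}
\bE[\alpha_j(a,b)^\sigma]&\le C(a/b)^{\zeta(\sigma x_j)-\eps},&&j=1,2,4,\label{e.static}\\
\bE[\Pi_t(\cA_4(a,b))]&\le C(a/b)^{9/2},&&C/a\le t\le1,\label{e.dyn}\\
\bP(\alpha_\circ(a,b)<c_0)&\le C(a/b)^q,\label{e.circ}\\
\bP(|B_b|<a^4)&\le C(a/b)^q.\label{e.vol}
\end{align}
\end{corollary}

\begin{proof}
The functions $\alpha_j^\sigma$, $\Pi_t(\cA_4)$ and $\1\{\alpha_\circ<c_0\}$ are submultiplicative. Fix a large $L$ and apply Proposition \ref{p.one} to the finitely many ratios $K=e^m$, with $m$ an integer in $[L-1,3L]$. By monotonicity, this gives the hypothesis of Lemma \ref{l.boot} when $a\ge r_0$ (and $t\ge r_0/a$ for \eqref{e.dyn}). Smaller values of $a$ only change the constants.

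For \eqref{e.vol}, fix $a,b$. Let $X(A)=0$ if $A$ has a circuit each of whose vertices has at least $ca^4$ vertices within $A$-distance $b$, and let $X(A)=1$ otherwise. This function is submultiplicative. By (v), Lemma \ref{l.boot} applies to it when $a\ge r_0$. If $X(a,b)=0$, then a geodesic from $o$ to $\cC_b$ meets the circuit, so $|B_{2b}|\ge ca^4$. Adjusting constants gives \eqref{e.vol} for large $a$. For bounded $a$ it is trivial, since $|B_b|\ge\lfloor b\rfloor$.
\end{proof}

\section{Crossing costs have moments of some order}

A lower bound on $\P(E_r)$ requires control of every scale, including the rare ones at which the scaling limit is a poor approximation. We first extend Corollary \ref{c.all} from the root to all nearby vertices.

\begin{lemma}\label{l.unif}
Let $\eps\in(0,1]$, $q>0$, $r\ge1$ and $u\ge2$. Each of \textup{(a)} and \textup{(b)} fails with probability at most $Cu^{-q}$, and \textup{(c)} fails with probability at most $Cu^{-3/2}$.
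\begin{enumerate}
\item[(a)] $|B_s(v)|\ge s^4(s/r)^\eps$ for all $v\in B_{10r}$ and $s\le r/u$.
\item[(b)] If $r\ge u^{1+\eps}$, then $\alpha_\circ(A_v(r/u^{1+\eps},r/u))\ge c_0$ for all $v\in B_{10r}$.
\item[(c)] If $r\ge u$, then $o\notin H_{r/u}(v)$ for all $v\in B_{10r}\setminus B_{r/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $u$ is large. By \eqref{e.mtp}, H\"older's inequality and Lemma \ref{l.peel}, for any property $\mathsf P$ of rooted maps,
\begin{equation}\label{e.count}
\bE\,\#\{w\in B_{11r}:(T,w)\text{ has }\mathsf P\}=\bE[|B_{11r}|;\mathsf P]\le Cr^4\,\bP(\mathsf P)^{1/4}.
\end{equation}
Write $V(s)=s^4(s/r)^\eps$.

(a) After decreasing $\eps$, it suffices to treat $s=2^{-i}r/u$ with $i\ge0$. The inequality is trivial for $s<1$. If it fails for $v$, take the smallest such $s$ at which it fails. Then $B_{s/2}(v)$ has at least $V(s/2)$ vertices $w$, and each satisfies $|B_{s/2}(w)|<V(s)$. For the root, this last property has probability smaller than any power of $s/r$, by \eqref{e.vol}. Apply \eqref{e.count} and Markov's inequality, and sum over $s$.

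(b) Let $s=r/u^{1+\eps}$. If $v$ fails, then $\alpha_\circ(A_w(2s,r/(2u)))<c_0$ for every $w\in B_s(v)$, because this annulus is a sub-annulus of $A_v(s,r/u)$. On the event (a), there are at least $V(s)$ such $w$. Conclude by \eqref{e.circ} and \eqref{e.count}.

(c) Let $s=r/u$, and take $\eps$ small. If $v$ fails and $w\in B_s(v)$, then $o\in H_{2s}(w)$. The ball $B_{r/4}$ is connected and avoids $\cC_{2s}(w)$, so it is contained in $H_{2s}(w)$. By (a) and \eqref{e.vol}, we may assume that $|B_s(v)|\ge s^4u^{-\eps}$ and $|B_{r/4}|\ge r^4u^{-\eps}$. There are then at least $s^4u^{-\eps}$ vertices $w$ with $o\in H_{2s}(w)$ and $|H_{2s}(w)|\ge r^4u^{-\eps}$. By \eqref{e.mtp} and Lemma \ref{l.peel}, the expected number of such $w$ is
\[
\bE\big[|H_{2s}|;\ |H_{2s}|\ge r^4u^{-\eps}\big]\le Cs^4u^{-(4-\eps)(q'-1)},\qquad 1<q'<3/2 .
\]
Take $q'$ close to $3/2$ and apply Markov's inequality.
\end{proof}

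\begin{corollary}\label{c.geom}
Let $\eps>0$. Almost surely, for all large dyadic $r$, we have $|H_r|\le r^{4+\eps}$ and $H_r\subset B_{r^{1+\eps}}$. Moreover, $|B_s(v)|\ge s^4r^{-\eps}$ for all $v\in H_{2r}$ and $s\le r$.
\end{corollary}

\begin{proof}
Apply Borel--Cantelli to Lemma \ref{l.peel} and to Lemma \ref{l.unif}(a), with $u$ a small power of $r$. For every $\eps$, this gives the first bound, and the last bound for $v\in B_{10r}$.

If $H_r\not\subset B_{r^{1+\eps}}$, then $H_r$ contains a vertex $w$ at distance $r'=\lfloor r^{1+\eps}\rfloor$. The ball $B_{r'/2}(w)$ avoids $\cC_r$, so it lies in $H_r$. Its volume is at least $r^{4+2\eps}$, a contradiction. The last bound for $v\in H_{2r}$ now follows by applying the case $v\in B_{10r}$ at a slightly larger scale.
\end{proof}

Define the \textbf{costs} $\kappa=-\log\alpha_1$ and $\kappa_\circ=-\log\alpha_\circ$.

\begin{prop}\label{p.cost}
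The variables $\kappa_\circ(r,2r)$ and $\kappa(r,4r)$, $r\in\mathbb N$, are bounded in $L^{4/3}(\bP)$.
\end{prop}

\begin{proof}
\emph{Circuits.} Suppose that (a) and (b) of Lemma \ref{l.unif} hold with $\eps=1$, and let $s=r/u^2$. We claim that
\[
\kappa_\circ(r,2r)\le Cu^{10}\,|B_{2r}|/r^4 .
\]
If $s<4$, it suffices to open all of $\cC_r$. Otherwise, take a maximal subset of $\cC_r$ whose points are at mutual distance more than $s/2$. By (a), it has at most $Cu^{10}|B_{2r}|/r^4$ points. By (b) and Harris' inequality, opening a circuit in $A_v(s,r/u)$ for each of these points $v$ costs at most $\log(1/c_0)$ per point.

The interiors of these circuits cover $\cC_r$ and lie in $H_{2r}$. The outer boundary of their union is therefore an open circuit of $A(r,2r)$, which proves the claim. The smallest admissible dyadic $u$ has all moments bounded. The $L^{4/3}$ bound follows from H\"older's inequality and Lemma \ref{l.peel}.

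\smallskip\noindent\emph{Crossings.} Suppose that (b) and (c) hold with $\eps=1/10$, and let $s=r/u^{11/10}$. We claim that $\kappa(r,4r)\le Cu^{11/10}$. If $s<4$, it suffices to open the geodesic segment $\mathsf g[r,4r]$. Otherwise, take points $v$ along this segment with spacing $\lfloor s/2\rfloor$, and open a circuit in each $A_v(s,r/u)$. This costs at most $Cu^{11/10}$.

Keep only the circuits whose interiors are maximal for inclusion. Their interiors still cover the segment, and two of them with overlapping interiors must intersect. So their union is connected. By (c), none of them surrounds $o$. Hence the one surrounding $\mathsf g(r)$ meets $\mathsf g[0,r]$, and the one surrounding $\mathsf g(4r)$ meets $\mathsf g[4r,\infty)$. The union thus contains a crossing of $A(r,4r)$, which proves the claim.

It follows that $\bP(\kappa(r,4r)>Cu^{11/10})\le Cu^{-3/2}$. This suffices, since $15/11>4/3$.
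\end{proof}

Gluing crossings with circuits, we obtain $\|\kappa(r,Kr)\|_{4/3}\le C\log K$ for $K\ge2$. For dyadic $r\ge4$, define the gluing event and its cost by
\[
G_r=\cA_\circ(r/4,r/2)\cap\cA_1(r/4,8r)\cap\cA_\circ(4r,8r),\qquad\kappa_*(r)=-\log\P(G_r).
\]
Then $\kappa_*(r)$ is bounded in $L^{4/3}$. By Borel--Cantelli and Fatou's lemma, almost surely along dyadic $r$,
\begin{equation}\label{e.glue}
\kappa_*(r)=o(\log r)\qquad\text{and}\qquad\liminf_{r\to\infty}\kappa_*(r)<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.arm}]
By Corollary \ref{c.geom}, it suffices to prove that almost surely
\begin{equation}\label{e.arm}
\P(E_r)=r^{-5/8+o(1)}.
\end{equation}
For the upper bound, use \eqref{e.static} with small $\sigma$, noting that $\zeta(\sigma x_1)=5\sigma/8+O(\sigma^2)$. Then apply Markov's inequality and Borel--Cantelli along dyadic $r$.

For the lower bound, fix a large power of two $K$. By Harris' inequality,
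\begin{equation}\label{e.sum}
-\log\P(E_{K^{n+1}})\le C(T)+\sum_{j=1}^n\big[\kappa(K^j,8K^{j+1})+\kappa_\circ(K^j,8K^j)\big].
\end{equation}
Let $\xi_j$ be either of the two summands, and let $\xi_j^+$ be the same cost with the radii modified as in Lemma \ref{l.dec}. Put $m=\limsup_j\bE\xi_j^+$. For the circuits, $m\le C$ uniformly in $K$. For the crossings, $m\le(5/8+o(1))\log K$ as $K\to\infty$, by Proposition \ref{p.one}(iii) and the $L^{4/3}$ bound. It therefore remains to show that almost surely
\[
\limsup_{n\to\infty}\frac1n\sum_{j\le n}\xi_j\le m .
\]

By the $L^{4/3}$ bound and Borel--Cantelli, $\max_{j\le n}\xi_j\le n^{4/5}$ for all large $n$. Let $\theta=n^{-9/10}$, and split $\{1,\dots,n\}$ into residue classes modulo $\lceil n^{1/20}\rceil$. For a class $J$, apply Lemma \ref{l.dec} repeatedly to the variables $\exp(\theta(\xi_j\wedge n^{4/5})-1)$, with $u\ge2^{n^{1/20}}$. The total error is $o(e^{-n})$. Since $\theta n^{4/5}\to0$, we get
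\begin{align*}
\bE\exp\Big(\theta\sum_{j\in J}\xi_j\wedge n^{4/5}\Big)&\le\prod_{j\in J}\big(1+(1+o(1))\,\theta\,\bE\xi_j^+\big)+o(1)\\
&\le2e^{(m+o(1))\theta|J|}.
\end{align*}
Now $\theta|J|\asymp n^{1/20}$. So the truncated sum over $J$ exceeds $(m+\eps)|J|$ with probability at most $C\exp(-c\eps n^{1/20})$. This is summable over all classes and all $n$. Inserting the result in \eqref{e.sum} and letting $K\to\infty$ proves \eqref{e.arm}.
\end{proof}

\section{Proof of the main result}

Let $\mathscr E_v$ be the set of times at which $v$ is in an infinite open cluster. By unimodularity, an almost sure property of the root holds at every vertex. So it suffices to prove that $\dim\mathscr E_o=3/8$.

In this section, $r$ and $R$ are powers of two, $\eps>0$ is small, and $S=r^{1-\eps}$. We use the following claim, whose proof is given at the end.

\begin{claim}\label{cl.shell}
For each $r$, let $\pi_r(v)\ge0$ be a measurable function of $(T,v)$. Almost surely, for all large $r$:
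\begin{enumerate}
\item[(i)] for every $v\in H_{2r}\setminus H_r$, we have $H_S(v)\subset H_{3r}\setminus H_{r/2}$;
\item[(ii)] $\sum_{v\in H_{3r}}\pi_r(v)\le r^{4+\eps}\,\bE\pi_r(o)$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Theorem \ref{t.main}, lower bound]
Fix a small $\delta>0$ and $\eps\le\delta/40$. Set $s=r^{1-\delta}$ and $t_r=r^{-1+2\delta}$.

\smallskip\noindent\emph{Step 1: pivotal blocks at two times.}
Choose a maximal set $\{v_i\}\subset H_{2r}\setminus H_r$ of vertices at mutual distance more than $s$. The blocks $D_i=B_s(v_i)$ cover this shell. Put
\[
\pi_r(w)=\Pi_{t_r}\big(\cA_4(A_w(3s,S/2))\big),\qquad\Pi^{(i)}=\Pi_{t_r}\big(\cA_4(A_{v_i}(2s,S))\big).
\]
Then $\Pi^{(i)}\le\pi_r(w)$ for every $w\in B_{s/2}(v_i)$. These balls are disjoint, and have volume at least $s^4r^{-\eps}/16$ by Corollary \ref{c.geom}. Claim \ref{cl.shell}(ii) and \eqref{e.dyn} give
\[
\sum_i\Pi^{(i)}\le Cr^{2\eps}(r/s)^4(s/S)^{9/2}.
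\]
This is where the inequality $\zeta(2x_4)>4$ is used. Together with \eqref{e.glue}, it shows that almost surely, for all large $r$,
\begin{equation}\label{e.small}
e^{2\kappa_*(r)}\sum_i\Pi^{(i)}\le r^{-\delta/4}.
\end{equation}

\smallskip\noindent\emph{Step 2: resampling one block.}
Let $R\ge16r$ and $t\ge t_r$, and let $\bp$ have all entries at least $1-e^{-t}$. Suppose that $D_i$ is pivotal for $E_R$. Then $E_{r/2}$ and $\cA_1(4r,R)$ occur.

The event $\cA_4(A_{v_i}(2s,S))$ occurs too. Indeed, open $D_i$ and take an open path from $o$ to $\cC_R$. Its parts before the first visit and after the last visit to $D_i$ both cross this annulus. They are not joined within the annulus, since $E_R$ fails when $D_i$ is closed.

By Claim \ref{cl.shell}(i), the three events depend on disjoint sets of vertices. Also, $E_{r/2}\cap G_r\cap\cA_1(4r,R)\subset E_R$. Parts (2) and (1) of Lemma \ref{l.three} therefore give
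\begin{align*}
\Pi_\bp(E_R)-\Pi_{\bp^{D_i}}(E_R)&\le\Pi_\bp(E_{r/2})\,\Pi_\bp(\cA_1(4r,R))\,\Pi^{(i)}\\
&\le e^{2\kappa_*(r)}\,\Pi^{(i)}\,\Pi_\bp(E_R).
\end{align*}

\smallskip\noindent\emph{Step 3: the correlation bound.}
Let $t\in(0,1]$. Let $\bar r$ be the smallest power of two that exceeds both $t^{-1/(1-2\delta)}$ and a large constant depending on $T$. Suppose that $R\ge64\bar r$.

Start from $p_v\equiv1-e^{-t}$, and fully resample, one at a time, all blocks of all shells with $\bar r\le r\le R/16$. By Step 2 and \eqref{e.small}, this decreases $\Pi_\bp(E_R)$ by a factor at most $2$. At the end, the two configurations are independent on $H_{R/8}\setminus H_{\bar r}$. Hence
\[
\Pi_t(E_R)\le2\,\P(E_{\bar r})\,\alpha_1(2\bar r,R/8)^2\le2e^{2\kappa_*(\bar r)+2\kappa_*(R/8)}\,\frac{\P(E_R)^2}{\P(E_{\bar r})}.
\]
The second inequality comes from gluing with $G_{\bar r}$ and $G_{R/8}$. If $R<64\bar r$, we simply use $\Pi_t(E_R)\le\P(E_R)$.

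By \eqref{e.glue}, there is a sequence of radii $R\to\infty$, depending on $T$, along which $\kappa_*(R/8)$ is bounded. Using \eqref{e.arm} and \eqref{e.glue}, we conclude that along this sequence
\begin{equation}\label{e.corr}
\P(\omega_0\in E_R,\ \omega_t\in E_R)\le C(T,\delta)\,t^{-5/8-2\delta}\,\P(E_R)^2,\qquad0<t\le1 .
\end{equation}

\smallskip\noindent\emph{Step 4: the second moment method.}
We finish as in \cite{SS}. Let $\beta<3/8-2\delta$. The random measures $\1\{\omega_t\in E_R\}\,dt/\P(E_R)$ on $[0,1]$ have mean mass $1$. By \eqref{e.corr}, their masses have bounded second moments and their $\beta$-energies have bounded means. So with positive probability they have a nonzero subsequential limit of finite $\beta$-energy.

This limit is carried by $\bigcap_R\overline{\{t:\omega_t\in E_R\}}$. Each point of that set is either in $\mathscr E_o$ or one of the countably many times at which a clock rings. By Frostman's lemma, $\dim(\mathscr E_o\cap[0,1])\ge\beta$ with positive probability. Given $T$, the dynamics is a product of independent mixing chains, so it is ergodic under time shifts. Hence $\dim\mathscr E_o\ge\beta$ almost surely. Let $\delta\to0$.
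\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}, upper bound]
Counting the pivotal vertices of $E_R$ would require arm estimates along the rough boundary $\cC_R$. We avoid this by using a Lipschitz test function. Let $\varrho(\omega)$ be the largest $k\le2R$ such that $E_k$ occurs, or $0$ if there is none. Set
\[
F=(\varrho-R)_+/R .
\]
Then $F=1$ when $o$ is in an infinite cluster, and $\E F^2\le\P(E_R)$. We show that almost surely
\begin{equation}\label{e.energy}
\sum_v\E(\nabla_vF)^2\le C(T,\eps)\,R^{3/8+O(\eps)}.
\end{equation}

Only vertices of $H_{2R}$ contribute. Let $v\in H_{2r}\setminus H_r$, with $r\le R$ large, and suppose that $\nabla_vF\ne0$. With $v$ closed, let $\cK$ be the cluster of $o$ and let $k=\varrho$. Let $k+\Delta$ be the value of $\varrho$ when $v$ is open. The cluster $\cK$ is adjacent to $v$ and lies strictly inside $\cC_{k+1}$, so $v\in H_{k+1}$. By Claim \ref{cl.shell}(i), $o\notin H_S(v)$. We make three observations.
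\begin{itemize}
\item The event $E_{r/2}$ occurs.
\item The event $\cA_4(A_v(1,b))$ occurs for $b\le S\wedge(\Delta-1)$. Indeed, $\cK$ crosses this annulus. So does another open cluster, which joins a neighbour of $v$ to $\cC_{k+\Delta}$, because $H_b(v)\subset H_{k+\Delta}$.
\item The event $\cA_2(A_v(1,S))$ occurs. Indeed, $\cK$ provides an open crossing. Without a closed crossing there would be an open circuit around $v$, which would belong to $\cK$. Opening $v$ would then only add vertices inside this circuit, and $\varrho$ would not change.
\end{itemize}

Let $b$ be the power of two with $b\le\Delta<2b$, so that $|\nabla_vF|\le1\wedge(2b/r)$. By independence on disjoint vertex sets, $\E(\nabla_vF)^2\le4\,\P(E_{r/2})\,\pi_r(v)$, where now
\begin{align*}
\pi_r(v)={}&\alpha_4\big(A_v(1,r^{1-3\eps}/2)\big)\\
&+\sum_{\text{dyadic }b\le r^{1-3\eps}}\frac{b^2}{r^2}\,\alpha_4\big(A_v(1,b/2)\big)\,\alpha_2\big(A_v(br^\eps,S)\big).
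\end{align*}
Apply Lemma \ref{l.dec} with $u=r^\eps$, and then \eqref{e.static} with $\zeta(x_4)=3$ and $\zeta(x_2)=1$. This gives
\[
\bE\pi_r(o)\le Cr^{O(\eps)}\Big(r^{-3}+\sum_b\frac{b^2}{r^2}\cdot b^{-3}\cdot\frac br\Big)\le Cr^{-3+O(\eps)}.
\]
By Claim \ref{cl.shell}(ii) and \eqref{e.arm}, the shell contributes at most $r^{-5/8+4-3+O(\eps)}$. Summing over $r\le R$ proves \eqref{e.energy}.

Lemma \ref{l.three}(3) now shows that $\mathscr E_o$ meets a given time interval of length $1/R$ with probability at most $C(T,\eps)R^{-5/8+O(\eps)}$. So the expected number of such intervals needed to cover $\mathscr E_o\cap[0,1]$ is at most $C(T,\eps)R^{3/8+O(\eps)}$. Hence $\dim\mathscr E_o\le3/8$ almost surely.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl.shell}]
(i) We have $H_S(v)\subset H_{2r+S}\subset H_{3r}$. Suppose that $o\in H_S(v)$. Then the ray $\mathsf g$ meets $\cC_S(v)$ at some vertex $v'$, and $o\in H_{2S}(v')$. Moreover $r-S\le d(o,v')\le2r+S$. For large $r$ this is excluded by Lemma \ref{l.unif}(c) with $u=r^\eps/2$, and Borel--Cantelli.

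So $o\notin H_S(v)$. The ball $B_{r/2}$ is connected and avoids $\cC_S(v)$, so it is disjoint from $H_S(v)$. Thus $H_S(v)$ is a connected set that avoids $\cC_{r/2}$ and contains $v\notin H_{r/2}$. It is therefore disjoint from $H_{r/2}$.

(ii) Let $r'=r^{1+\eps/10}$ and $V=r^{4+\eps/2}$. By \eqref{e.mtp},
\[
\bE\sum_{v\in B_{r'}}\pi_r(v)\1\{|B_{r'}(v)|\le V\}=\bE\big[\pi_r(o)\,|B_{r'}|;\ |B_{r'}|\le V\big]\le V\,\bE\pi_r(o).
\]
By Corollary \ref{c.geom}, almost surely for large $r$ we have $H_{3r}\subset B_{r'}$, and $|B_{r'}(v)|\le|B_{2r'}|\le V$ for all $v\in B_{r'}$. Markov's inequality and Borel--Cantelli complete the proof.
\end{proof}

\end{document}
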